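\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\Irr}{\operatorname{Irr}}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\Hom}{\operatorname{Hom}}
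\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Gevrey solutions of arbitrary linear systems of partial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the support of the Gevrey irregularity complexes of any
coherent $\cD$--module along a smooth hypersurface, and we prove that at
generic points of this support their cohomology lies in a single degree.
This extends the slope comparison theorem of Laurent and Mebkhout from
holonomic systems to all linear systems. We also prove that the formal and
the convergent solution complexes of a coherent $\cD$--module agree if and
only if the module is Fuchsian. This gives the converse of the theorems of
Baouendi--Goulaouic and Laurent--Monteiro Fernandes.
\end{abstract}

\section*{Introduction}

A linear system with holomorphic coefficients
$$\sum_{j=1}^a P_{ij}(x,t,\partial_x,\partial_t)\,u_j=0,\qquad
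(x,t)\in\CC^m\times\CC,$$
defines a coherent $\cD$--module $\cM$. Its formal solutions along the
hypersurface $Y=(t=0)$ may diverge, as Kovalevskaya observed for the heat
equation. The difference between formal and convergent solutions is measured
by the irregularity complex $\Irr_Y(\cM)$, and the rate of divergence by the
Gevrey complexes $\Irr^{(s)}_Y(\cM)$. One would like to read from the
equations whether divergence occurs and which Gevrey orders appear.

For ordinary differential equations this was done by Malgrange \cite{Mal}
and Ramis \cite{Ra}. For holonomic modules, Mebkhout \cite{Me} proved that
the irregularity complexes are perverse. Laurent and Mebkhout \cite{LM} then
proved that the orders at which these complexes jump are the algebraic slopes
of \cite{L87}. Fern\'andez-Fern\'andez and Castro-Jim\'enez \cite{FC}
obtained both facts for hypergeometric systems in two variables by estimating
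the recurrence satisfied by the coefficients of a solution. Hypergeometric
systems in more variables are studied in \cite{F}, \cite{BF} and \cite{Tan}.

Without holonomicity the solution spaces have infinite dimension and the
index theorems used in \cite{LM} are not available. The general results known
to us give sufficient conditions for the vanishing of irregularity. Baouendi
and Goulaouic \cite{BG} treated Fuchsian operators, Laurent and Monteiro
Fernandes \cite{LMF} treated Fuchsian systems, and Gevrey versions are due to
Laurent \cite{L87}, \cite{L99}. Necessary conditions are known for the Cauchy
problem for one equation or a square system (Mizohata \cite{Miz}, Miyake
\cite{Mi}, Matsumoto and Yamahara \cite{MY}). See also \cite{MH} for Gevrey
indices of single operators.

Here we answer both questions for every coherent module. The symbols of the
equations define analytic subsets $\Sigma^\sigma\subset Y$ for
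$1<\sigma\leq\infty$. We prove that the solution complex with values in
Gevrey series of order $s$ modulo those of order $r$ has support exactly
$\bigcup_{r<\sigma\leq s}\Sigma^\sigma$. At generic points of this set the
complex is concentrated in the degree given by the codimension (Theorem
\ref{A}). We then prove that $\Irr_Y(\cM)$ vanishes if and only if $\cM$ is
Fuchsian along $Y$ (Theorem \ref{B}).

As in \cite{FC}, we regard the system as a recurrence for the coefficients of
$u=\sum u_n(x)t^n$. In general the $u_n$ are also subject to differential
constraints. To leading order in $n$ we separate the constraints from a first
order recurrence which can be solved both forwards and backwards. Solving
forwards gives the concentration in one degree. Solving in both directions
from a large index, together with Baire's theorem, gives the non-vanishing.

Section \ref{s1} fixes the notation. In Section \ref{s2} we define the sets
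$\Sigma^\sigma$ and construct free resolutions. Section \ref{s3} contains a
perturbation theory for operators on Gevrey series, and Section \ref{s4} a
Cartan--K\"ahler theorem which is uniform in $n$. The two theorems are proved
in Sections \ref{s5} and \ref{s6}.

Several tools are adapted from other work. Lemma \ref{finite} is a form of
Laurent's finiteness theorem \cite{L87} (compare \cite{ACG}). Lemma \ref{hnn}
is a Mayer--Vietoris presentation as in \cite{W}, and we invert it in two
directions as in \cite{Ran}. Lemma \ref{delta} is a version of the
$\delta$--estimate \cite{Sw}. The holonomic case of Proposition \ref{fuchs}
is due to Laurent \cite{L15}, and the convexity argument in our proof is
modelled on \cite{BS}.

\section{Gevrey series}\label{s1}

Our statements are local. We take $X$ open in $\CC^m\times\CC$ and $Y=(t=0)$,
and we write $\partial_i=\partial/\partial x_i$ and $\theta=t\partial_t$.
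Let $\cG_\infty$ be the formal completion of $\cO_X$ along $Y$. For
$1\leq s<\infty$, let $\cG_s$ be the subsheaf of series $\sum u_n(x)t^n$ such
that $\sum n!^{1-s}u_n(x)t^n$ converges. Thus $\cG_1=\cO_{X|Y}$. The
\emph{Gevrey index} of a germ is the infimum of the $s$ for which it belongs
to $\cG_s$.

Let $\cM$ be a coherent left $\cD_X$--module. For $1\leq r\leq s\leq\infty$
we put
$$\cQ_{r,s}=\cG_s/\cG_r,\qquad
\Irr^{r,s}(\cM)=\RR\cH om_{\cD_X}(\cM,\cQ_{r,s}).$$
Mebkhout's complexes are $\Irr_Y^{(s)}=\Irr^{1,s}$ and
$\Irr_Y=\Irr^{1,\infty}$. For $r\leq q\leq s$ there is a distinguished
triangle
\begin{equation}\label{tri}
\Irr^{r,q}(\cM)\to\Irr^{r,s}(\cM)\to\Irr^{q,s}(\cM)\xrightarrow{+1}.
\end{equation}
The support of a complex is the closure of the set of points where its stalk
is not acyclic. Since $\cM$ locally has a finite free resolution, only
finitely many terms of any other resolution will matter.

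\section{The symbols of a coherent module}\label{s2}

Let $\cA=\cO_{X|Y}\langle\theta,\partial_1,\dots,\partial_m\rangle$ and
$\DD=\cA[t^{-1}]$. As $t$ is bijective on $\cQ_{r,s}$, we can compute
$\Irr^{r,s}(\cM)$ from the $\DD$--module $\cM[t^{-1}]$. We fix a presentation
$\cM[t^{-1}]=\DD^a/\cI$.

A term $f(x)t^j\theta^k\partial^\beta$ has \emph{bidegree} $(k+|\beta|,j)$
and \emph{$\sigma$--order} $k+|\beta|-(\sigma-1)j$. The graded ring of $\DD$
for the $\sigma$--order is $\cO_Y[t^{\pm1},\theta,\xi]$ if $1<\sigma<\infty$,
and $\cO_{X|Y}[t^{-1},\theta,\xi]$ if $\sigma=1$. We write
$\gr^\sigma\cM=(\gr^\sigma\DD)^a/\gr^\sigma\cI$. For $\sigma>1$ we put
$$M_\sigma=\gr^\sigma\cM/(\theta-1)\gr^\sigma\cM .$$
Denoting the class of $t$ by $z$, this is a module over
$$R=R_0[z^{\pm1}],\qquad R_0=\cO_Y[\xi].$$
Let also $\cU$ be the image of $\cA^a$ in $\cM[t^{-1}]$. Then $\cN=\cU/t\cU$
is a coherent $\cD_Y[\theta]$--module. The elements of $\cO_Y[\theta]$ which
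kill its generators form a coherent ideal $\mathfrak a$, with zero set
$W\subset Y\times\CC$.

\begin{definition}
For $1<\sigma<\infty$, $\Sigma^\sigma\subset Y$ is the support of the sheaf
$M_\sigma$. The set $\Sigma^\infty$ consists of the $p\in Y$ such that
$(p,\infty)$ is in the closure of $W$ in $Y\times\mathbb P^1$.
\end{definition}

For finite $\sigma$, the set $\Sigma^\sigma$ is the closure of the projection
of the part of Laurent's microcharacteristic variety where the symbol of
$\theta$ does not vanish. We have $p\notin\Sigma^\sigma$ if and only if
$\cI_p$ contains elements with symbols $\theta^ke_1,\dots,\theta^ke_a$ for
some $k$, where $(e_i)$ is the basis of $\DD^a$. This is an open condition on
$\sigma$. We have $p\notin\Sigma^\infty$ if and only if $\mathfrak a_p$
contains a polynomial which is monic in $\theta$.

A free module is \emph{weighted} if an order is assigned to each basis
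vector.

\begin{lemma}\label{res}
Let $1\leq\sigma<\infty$ and $p\in Y$. The presentation of $\cM[t^{-1}]_p$
extends to a resolution by weighted free modules of finite rank, with
differentials of $\sigma$--order $\leq0$, such that:
\begin{enumerate}
\item[i)] the symbols of the differentials form a resolution of
$\gr^\sigma\cM_p$;
\item[ii)] these symbols contain no negative power of $t$, and the complex
obtained from them by putting $t=0$ is exact in positive degrees.
\end{enumerate}
If $\sigma>1$, we can ask for ii) with $t^{-1}$ in place of $t$. If $\sigma$
is irrational, the symbols can be taken independent of $t$.
\end{lemma}

\begin{proof}
Let $N$ be a submodule of a weighted free module $L$. We find generators
$P_i$ of $N$ whose symbols generate $\gr N$, and such that each homogeneous
relation between the symbols lifts to a relation between the $P_i$. Part i)
follows by iteration. The Rees rings used below are Noetherian: when filtered
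by the usual order, they have commutative graded rings of finite type over
$\cO_{X,p}$.

If $\sigma$ is rational, take homogeneous generators of the Rees module of
$N$. We may multiply them by powers of $t$ and add further elements. So we
can arrange that their symbols generate the part of $\gr N$ without negative
powers of $t$, over the corresponding subring of $\gr\DD$. Over that subring
the symbol complex then resolves a module without $t$--torsion. This gives
ii), and the argument for $t^{-1}$ is the same.

Let $\sigma$ be irrational, and let $L$ have integer weights. Every symbol
then has a single bidegree. Choose generators $P_i$ of $N$ whose symbols
generate $\gr N$ and do not involve $t$. Their orders are again integers.
Choose rational numbers $1<\sigma_1<\sigma<\sigma_2$ for which the $P_i$ have
the same symbols as for $\sigma$. The monoid
$$\Gamma=\{(k,j)\in\ZZ^2:\ k\leq(\sigma_1-1)j,\ k\leq(\sigma_2-1)j\}$$
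is finitely generated. Let $\mathbf D$ be the $\ZZ^2$--graded Rees ring whose
part of degree $\gamma$ consists of the operators with all bidegrees in
$\gamma+\Gamma$, and define $\mathbf L$ in the same way. Let
$\mathbf N\subset\mathbf L$ be generated by the $P_i$, each placed in the
bidegree of its symbol. Let $\mathfrak m$ be the ideal generated by the
central elements which correspond to $\Gamma\setminus\{0\}$. By the
Artin--Rees lemma,
$\mathbf N\cap\mathfrak m^B\mathbf L\subset\mathfrak m\mathbf N$ for some $B$.

Lift a relation of bidegree $\gamma$ between the symbols to
$f=\sum Q_iP_i\in N$. Cancel the symbol of $f$ by a combination of the $P_i$,
and repeat. All bidegrees stay in $\gamma+\Gamma$, so the $\sigma$--order of
the remainder tends to $-\infty$. After finitely many steps the remainder is
in $\mathbf N\cap\mathfrak m^B\mathbf L$, hence in $\mathfrak m\mathbf N$.
The relation therefore lifts.
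\end{proof}

\begin{lemma}\label{finite}
Near any point of $Y$ the modules $M_\sigma$ are coherent. There is a finite
set of rational numbers such that $M_\sigma$ is constant on each interval of
its complement in $(1,\infty)$.
\end{lemma}

\begin{proof}
Let $L_2\to L_1\to\DD^a$ be a complex of $\sigma$--order $\leq0$ in which
$L_1$ has image $\cI$. If its symbol complex is exact in the middle, then
$\gr^\sigma\cI$ is the image of $\gr^\sigma L_1$. Indeed, suppose that a
preimage of $f\in\cI$ has larger order than $f$. Then we can lower its order
by subtracting an element coming from $L_2$. This process ends, because only
finitely many of the orders which can occur in it exceed a given bound.

Exactness of symbol complexes extends from a point to a neighborhood by
coherence. For $\sigma'$ slightly larger than $\sigma$, the
$\sigma'$--symbols of the first differentials in Lemma \ref{res} are the
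$\sigma$--symbols with $t=0$. Hence $M_{\sigma'}$ is constant for these
$\sigma'$. The same argument applies on the left of $\sigma$, and on a whole
neighborhood of $\sigma$ if $\sigma$ is irrational.

Finally, a free resolution of $\cU_p$ over $\cA_p$ reduces modulo $t$ to a
resolution of $\cN_p$. Taking enough generators at each step, we can assume
that the principal symbols of the reduction, for the usual order, form a
resolution too. These are the $\sigma$--symbols for all large $\sigma$. We
conclude by the compactness of $[1,\infty]$.
\end{proof}

In particular the sets $\Sigma^\sigma$ are analytic and locally finite in
number. They do not depend on the presentation, and they can only decrease on
passing to a submodule. For $\sigma$ rational or infinite this is the usual
Artin--Rees argument, and Lemma \ref{finite} gives the other cases. In the
same way, $p\notin\Sigma^\infty$ if and only if each element of
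$\cM[t^{-1}]_p$ is killed by an operator
\begin{equation}\label{bf}
b(x,\theta)+tQ,\qquad b\in\cO_{Y,p}[\theta]\text{ monic},\quad Q\in\cA_p .
\end{equation}

For $\sigma'$ slightly larger than $\sigma\geq1$, the module $M_{\sigma'}$ is
graded by the powers of $z$. We denote its part of degree $0$ by
$M_{\sigma+}$. Putting $\theta=1$ is exact on graded modules. So the two
complexes in Lemma \ref{res} give free resolutions of $M_{\sigma,p}$ over
$R_p$ and of $M_{\sigma+,p}$ over $R_{0,p}$.

\begin{lemma}\label{hnn}
Locally there are coherent $R_0$--submodules $N_0,N_1$ of $M_\sigma$,
injective maps $\iota_0,\iota_1:N_1\to N_0$ and an exact sequence
$$0\to N_1[z^{\pm1}]\xrightarrow{\ \iota_0-z\iota_1\ }N_0[z^{\pm1}]\to
M_\sigma\to0 .$$
\end{lemma}

\begin{proof}
Take a finite presentation whose relations involve only $1,z,\dots,z^k$, with
$k\geq1$. Let $N$ be the $R_0$--span of the generators. Put
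$N_0=\sum_{j=0}^kz^jN$ and $N_1=\sum_{j=0}^{k-1}z^jN$. Let $\iota_0$ be
multiplication by $z$ in $M_\sigma$, and let $\iota_1$ be the inclusion. The
first map is injective because $\iota_1$ is. Its cokernel is generated by the
given generators, and they satisfy the given relations there. So the cokernel
is $M_\sigma$.
\end{proof}

\section{Operators on Gevrey series}\label{s3}

We work with germs at $p=0$ and with series
$u=\sum_{n\geq1}\sum_\alpha c_{n,\alpha}x^\alpha t^n$. Omitting $n=0$ does
not change $\cQ_{r,s}$. Functions of $(n,\alpha)$ act diagonally on series,
and $\theta$ acts as $n$. We fix a splitting $x=(x',x'')$ with
$x''\in\CC^c$, and we put
$$\lambda=1+\frac{|\alpha|}n,\qquad
\Big|\sum c_\alpha x^\alpha\Big|_{n,\rho}
=\sum|c_\alpha|\,\rho^{|\alpha|}\frac{n!\,\alpha'!}{(n+|\alpha'|)!},$$
$$\|u\|_s=\sum|c_{n,\alpha}|\,|x^\alpha|_{n,\rho}\,
\eps^n\,n!^{1-s}\lambda^{-\nu n}.$$
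The last norm depends on $\rho,\eps>0$ and $\nu\geq0$. We have
$$(m+1)^{-n-|\alpha'|}\leq \frac{n!\,\alpha'!}{(n+|\alpha'|)!}\leq1,\qquad
e^{-\nu|\alpha|}\leq\lambda^{-\nu n}\leq1 .$$
So, for each fixed $\nu$, a series belongs to $\cG_s$ if and only if
$\|u\|_s<\infty$ for small $\rho$ and $\eps$. Powers of $n$ and $\lambda$ can
always be absorbed by decreasing $\rho$ and $\eps$.

\begin{definition}
An operator $\sum u_nt^n\mapsto\sum(P_nu_n)t^n$, given by its values on
monomials, is \emph{tame} if there are $C,\rho_0>0$ such that, for all $n$
and $\alpha$, the series $P_nx^\alpha$ vanishes to order at least
$|\alpha|-C$ and
$|P_nx^\alpha|_{n,\rho_0}\leq C\lambda^C|x^\alpha|_{n,\rho_0}$.
\end{definition}

The first condition allows us to replace $\rho_0$ by any smaller radius, and
then to insert weights $\lambda^l$ and $\lambda^{-\nu n}$ on both sides,
without changing the exponent of $\lambda$. Hence tame operators form a ring
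$T$. It contains $\cO_{Y,p}$, the bounded functions of $\theta$, and
$\xi_i=\theta^{-1}\partial_i$. We put $\bar T=T/\theta^{-1}T$. Since
$[\xi_i,f]=\theta^{-1}\partial_i(f)$, we get a ring homomorphism
$R_{0,p}\to\bar T$.

Let $V$ be the space of sequences $(v_n)$ such that $|v_n|_{n,\rho}$ is
bounded for some $\rho$, modulo those for which $|v_n|_{n,\rho}\to0$ for some
$\rho$. It is a left $\bar T$--module.

Now fix $\sigma\geq1$. Put $z=t\theta^{\sigma-1}$ and
$z^{-1}=\theta^{1-\sigma}t^{-1}$, where the term of degree $0$ in $t$ is
dropped. Let $\cB^+$ be the ring generated by $T$, by $z$, and by the
operators $\theta^wf\theta^{-w}$ with $f\in\cO_{X,p}$ and $w\in\RR$. Let
$\cB$ be generated by $\cB^+$ and $z^{-1}$. We denote by $\cP$ the two-sided
ideal of $\cB^+$ generated by $z$, and by $\cJ$ the two-sided ideal of $\cB$
generated by the $\theta^{-\kappa}$, $\kappa>0$. Since
$t=z\theta^{1-\sigma}$, the difference $\theta^wf\theta^{-w}-f(x,0)$ belongs
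to $\cP$, and also to $\cJ$ if $\sigma>1$.

We write $P\prec n^a\lambda^b$ if for all real $k,l$ there is $C$ such that
$\|n^k\lambda^lPu\|_s\leq C\|n^{k+a}\lambda^{l+b}u\|_s$. For small $\rho$ and
$\eps$, and with constants independent of $\eps$, we have
\begin{equation}\label{est}
\begin{gathered}
P\prec\lambda^{C_P}\quad(P\in T),\qquad \theta^wf\theta^{-w}\prec1,\\
\eps^{-1}z\prec n^{\sigma-s}\lambda^{-\nu},\qquad
\eps z^{-1}\prec n^{s-\sigma}\lambda^{\nu+1},
\end{gathered}
\end{equation}
where $C_P$ does not depend on $\nu$. It is enough to check this on
monomials. For $f$, use that $x_i$ and $t$ have norms at most $\rho$ and
$\eps$. For $z^{\pm1}$, use that $n\log\lambda$ increases by
$\log\lambda+O(1)$ when $n$ is replaced by $n+1$. In particular $\cB$ acts on
all the $\cQ_{r,s}$ with $s<\infty$.

Let $\chi$ be the projection onto the monomials with $n\geq n_1$ and
$|\alpha|\leq n(\log n)^2$, where $n_1$ is to be chosen. For finite $s$, the
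operator $1-\chi$ sends $\cG_s$ into $\cG_1$. So $\chi$ is the identity on
$\cQ_{r,s}$. The estimates (\ref{est}) have two consequences.
\begin{enumerate}
\item[(P)] If $E\in\cP$ and $s\geq\sigma$, then $\|E\|_s$ is as small as we
wish, provided we take $\nu$ large, then $\rho$ small, then $\eps$ small.
\item[(J)] If $E\in\cJ$, there are $\kappa,\delta>0$ such that
$E\prec n^{-\kappa}\lambda^C$ for $|s-\sigma|\leq\delta$, with $C$ depending
on $\nu$. Hence $\|\chi E\chi\|_s\to0$ as $n_1\to\infty$.
\end{enumerate}

\begin{lemma}\label{inv}
Let $E=E_0+E_1$ be a square matrix, where $E_0$ has entries in $\cP$ and
$E_1$ has entries in $\cJ$. For $r\leq s$ close enough to $\sigma$, the
operator $1+E$ on $\cQ_{r,s}$ is surjective if $s\geq\sigma$. It is bijective
if $r\geq\sigma$ or if $E_0=0$.
\end{lemma}

\begin{proof}
We can replace $E$ by $\chi E\chi$. Given a right hand side in $\cG_s$,
choose the parameters so that it has finite norm and
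$\|\chi E\chi\|_s\leq1/2$. The Neumann series gives a preimage.

For injectivity, let $u\in\cG_s$ with $(1+\chi E\chi)u\in\cG_r$. Choose the
same parameters for both norms, so that $\|u\|_s$ and
$\|(1+\chi E\chi)u\|_r$ are finite. Increasing $n_1$ changes $\chi$ on
finitely many monomials and preserves this. So we can assume that
$\chi E\chi$ has norm at most $1/2$ for both norms. Then $\|u\|_r<\infty$.
\end{proof}

Conjugation by $z$ shifts the sequence $(P_n)$ and induces an automorphism of
$\bar T$ which fixes the image of $R_{0,p}$. Let $\Lambda=\bar T[z^{\pm1}]$
be the skew Laurent ring, and let $\Lambda^\pm=\sum_{j>0}z^{\pm j}\bar T$.
There are ring homomorphisms $R_p\to\Lambda\to\cB/\cJ$. The space
$\mathbf V$ of all formal sums $\sum_{j\in\ZZ}z^jv_j$ with $v_j\in V$ is a
left $\Lambda$--module. The next lemma is our source of divergent series.

\begin{lemma}\label{baire}
Let $1\leq r<\sigma$. Let $\Delta,\Pi$ be matrices over $\cB$ which are
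congruent modulo $\cJ$ to matrices $\bar\Delta,\bar\Pi$ over $\Lambda$.
Assume that there are matrices $\bar G_\pm$ over $\Lambda$ such that
$\bar\Delta\bar G_\pm-1$ has entries in $\Lambda^\pm$. If
$\ker\Delta\subset\ker\Pi$ on $\cQ_{r,\sigma}$, then
$\ker\bar\Delta\subset\ker\bar\Pi$ on $\mathbf V$.
\end{lemma}

\begin{proof}
Lift the barred matrices to matrices $\Delta^0,\Pi^0,G_\pm$ over
$\sum_jz^jT$. Then $\Delta G_\pm=1+E_\pm$ and $E_\pm=E_\pm^0+E_\pm^1$, with
$E^0_\pm$ over $\sum_{j>0}z^{\pm j}T$ and $E^1_\pm$ over $\cJ$. Let
$v=\sum z^jv_j$ satisfy $\bar\Delta v=0$, and fix $j_0$. We must show that
$(\bar\Pi v)_{j_0}=0$.

Represent $v_j$ by a sequence $(v_{j,N})_N$. Fix a large $J$, and for
$N\to\infty$ put
$$v^N=\sum_{|j|\leq J}z^j(v_{j,N}t^N).$$
Choose $r'\in(r,\sigma)$ close to $\sigma$. We write
$\|\cdot\|_+=\|\cdot\|_\sigma$ and $\|\cdot\|_-=\|\cdot\|_{r'}$, and
$\omega_\pm=\|t^N\|_\pm$. Since $\bar\Delta v=0$, we can write
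$$\Delta v^N=a_++a_-+b,\qquad\|a_\pm\|_\pm=O(\omega_\pm),\qquad
\|b\|_+=o(\omega_+).$$
Here $a_\pm$ involves only powers $t^n$ with $\pm(n-N)\geq J-J_0$, and $J_0$
depends only on $\Delta^0$.

Let $\kappa$ be as in (J) for $E^1_\pm$ and $(\Pi-\Pi^0)G_\pm$. We take $r'$
so close to $\sigma$ that $\Pi G_\pm\prec n^{\kappa/2}\lambda^C$ and
$|j_0|(\sigma-r')<\kappa/2$. By (P), (J) and the last estimate in
(\ref{est}), we can choose the parameters so that $\chi E^0_\pm\chi$ and
$\chi E_\pm\chi$ have norm at most $1/2$, both for $\|\cdot\|_\pm$ and for
$\|n^\kappa\cdot\|_\pm$. Put $H_\pm=(1+\chi E_\pm\chi)^{-1}\chi$ and
$$u^N=v^N-G_+H_+(a_++b)-G_-H_-a_- .$$
Then $\chi\Delta u^N=0$.

For a series $u$, define $[u]_N\in\CC\{x\}$ by requiring that
$z^{j_0}([u]_Nt^N)$ be the term of $u$ of degree $N+j_0$ in $t$. For a
sufficiently small $\rho'$ we have
\begin{equation}\label{coef}
|[u]_N|_{N,\rho'}\leq C'N^{e_\pm-k}\,\omega_\pm^{-1}\,
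\|n^k\lambda^{-C}u\|_\pm,\qquad e_+=0,\quad e_-=|j_0|(\sigma-r').
\end{equation}
The sequence $[\Pi v^N]_N$ represents $(\bar\Pi v)_{j_0}$. We claim that
$[\Pi u^N]_N$ does too. The contribution of $b$ tends to $0$ by
(\ref{coef}), since $\Pi G_+\prec\lambda^C$ for $s=\sigma$. For the other two
terms we omit the sign and write
$$Ha=f^0+f^1,\qquad f^0=(1+\chi E^0\chi)^{-1}\chi a,\qquad f^1=-HE^1f^0 .$$
The series $f^0$ satisfies the same restriction on powers of $t$ as $a$. So
$[\Pi^0Gf^0]_N=0$ if $J$ was taken large enough. Also $\|f^0\|$ and
$\|n^\kappa f^1\|$ are $O(\omega)$, whence
$$\big\|n^{\kappa/2}\lambda^{-C}\big((\Pi-\Pi^0)Gf^0+\Pi Gf^1\big)\big\|
=O(\omega).$$
The claim now follows from (\ref{coef}).

Let $B$ be the Banach space defined by $\|\cdot\|_\sigma$ with parameters
$\rho/2,\eps/2,\nu$. Let $B_0$ be its closed subspace $\chi\Delta u=0$. Since
$\|\cdot\|_+\leq\|\cdot\|_-$, we have $u^N\in B_0$ and
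$\|u^N\|_B=O(\omega_-)$. By hypothesis $\Pi$ sends $B_0$ into $\cG_r$. So
$B_0$ is the union of the closed, convex, symmetric sets on which
$\|\Pi u\|_r\leq k$ for the parameters $1/k,1/k,0$. By Baire's theorem, $\Pi$
is bounded from $B_0$ to one of these norms. Therefore, for some $\rho''>0$,
$$|[\Pi u^N]_N|_{N,\rho''}\leq C^NN!^{\,r-r'} .$$
This tends to $0$, so $(\bar\Pi v)_{j_0}=0$.
\end{proof}

\section{Systems on $Y$ with a large parameter}\label{s4}

Let $Z=(x''=0)\subset Y$ and $S=\cO_{Z,p}[\xi']$. An ideal $I\subset S$ is
\emph{monic} if it is proper and has a Gr\"obner basis with leading
coefficients $1$ for the degree-lexicographic order.

For such an ideal, take the minimal multigraded free resolution of
$\CC[\xi']/\operatorname{in}(I)$. Its basis vectors $b$ have multidegrees
$\gamma_b$, and $\gamma_b=0$ only for the generator in homological degree
$0$. It lifts to a resolution of $S/I$. We write the transposed differential
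of the lift as $d_0+d_1$, where $d_0$ comes from the monomial resolution. A
term $f(x')\xi'^\beta$ in the entry of $d_1$ from $b$ to $b'$ satisfies
$\beta+\gamma_b<\gamma_{b'}$.

For $n\geq1$ let $\xi'$ act as $n^{-1}\partial'$, with coefficients written
on the left. Put $e_\alpha=n^{|\alpha|}x'^\alpha/\alpha!$. We say that
$e_\alpha b$ has \emph{height} $k=|\alpha|+|\gamma_b|$, and we use the
$\ell^1$--norm for which it has norm
$$\mu_n(k)=\prod_{j=1}^k(1+j/n)^{-1}.$$

\begin{lemma}\label{delta}
After rescaling the coordinates $x'$ and the basis vectors, there is an
operator $h_0$, bounded uniformly in $n$, such that
$$(d_0+d_1)h_0+h_0(d_0+d_1)=1+E,\qquad\|E\|\leq1/4,$$
in positive cohomological degrees. Neither $h_0$ nor $E$ lowers the height.
One rescaling of $x'$ serves for any finite set of monic ideals.
\end{lemma}

\begin{proof}
We have $\xi'^\beta e_\alpha=e_{\alpha-\beta}$, so $d_0$ preserves the
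multidegree $\alpha+\gamma_b$. In multidegree $\gamma$ it is the transpose of
the corresponding part of the monomial resolution. Its matrix depends only on
the set of $b$ with $\gamma-\gamma_b\in\NN^{m-c}$. There are finitely many
such sets, so $d_0$ has a bounded contraction $h_0$ in positive degrees which
preserves multidegrees.

Multiplication by $x_i'$ has norm at most $1$. The terms of $d_1$ do not
lower the height, so $\|d_1\|$ is at most the sum of the absolute values of
their Taylor coefficients. Choose $w$ with positive entries such that
$w\cdot(\gamma_{b'}-\gamma_b-\beta)>0$ for all these terms. Replace $x'_i$ by
$\tau^{w_i}x_i'$, and rescale the basis so that $d_0$ is unchanged. Each term
of $d_1$ acquires a positive power of $\tau$. It suffices to take $\tau$
small.
\end{proof}

\begin{definition}
A finitely generated $R_{0,p}$--module is \emph{standard} if it has a finite
filtration whose quotients $N'$ have the following properties: $x''N'=0$;
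each $\xi''_i$ is injective on $N'/(\xi''_1,\dots,\xi''_{i-1})N'$; and
$N'/\xi''N'$ is zero or an iterated extension of modules $S/I$ with $I$
monic.
\end{definition}

\begin{lemma}\label{generic}
Consider finitely many coherent $R_0$--modules supported in $Z$ near a point
$p_0$. For a suitable $\eta\in\CC^c$, after replacing $\xi''$ by
$\xi''-\eta$, they are standard at all points of a dense open subset of a
neighborhood of $p_0$ in $Z$.
\end{lemma}

\begin{proof}
Filter by the powers of $(x'')$. Choose $\eta_1,\dots,\eta_c$ successively so
that $\xi_i''-\eta_i$ avoids the finitely many associated primes of the
relevant stalks at $p_0$. Injectivity holds nearby by coherence. Filter the
final quotients by cyclic modules. Compute Gr\"obner bases over the field of
fractions of $\cO_{Z,p_0}$, and remove the zeros of the finitely many
denominators which occur.
\end{proof}

The replacement of $\xi''$ by $\xi''-\eta$ is realized by the change of
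coordinate $t\mapsto te^{\eta\cdot x''}$. It preserves $\theta$, the
$\sigma$--orders and the sheaves $\cG_s$, and it multiplies $z$ by a unit of
$\cO_Y$. So it does not change $M_{\sigma+}$, the modules $N_0,N_1$ of Lemma
\ref{hnn}, or the cokernels of $\iota_0,\iota_1$.

\begin{proposition}\label{ck}
Given finitely many standard modules $N$, we can rescale $x'$ so that, for
each of them:
\begin{enumerate}
\item[i)] $\Ext^i_{R_0}(N,\bar T)=0$ for $i\neq c$, and
$\Ext^c_{R_0}(N,\bar T)$ is a finitely generated projective right
$\bar T$--module;
\item[ii)] $\Ext^c_{R_0}(N,V)\neq0$ if $N\neq(x'',\xi'')N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi_i$ be the substitution $x''_i=0$, and let $\pi=\pi_1\cdots\pi_c$.
The operators $\pi_i$, $(x_i'')^{-1}(1-\pi_i)$ and $\pi_i\partial_i''$ are
tame. Hence $x''$ acts on $\bar T$ as a regular sequence, with quotient
$\pi\bar T$, and $\xi''$ acts as zero on this quotient. For a quotient $N'$
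of the filtration of $N$, change of rings gives
$$\Ext^{c+j}_{R_0}(N',\bar T)=\Ext^j_{R_0/(x'')}(N',\pi\bar T)
=\Ext^j_S(N'/\xi''N',\pi\bar T).$$
The same holds for $V$. By taking extensions we are reduced to
$\Ext^j_S(S/I,\pi\bar T)$ and $\Hom_S(S/I,\pi V)$, with $I$ monic.

On monomials, the ratio between the norm of Lemma \ref{delta} and
$|\cdot|_{n,1}$ lies between $C^{-1}\lambda^{-C}$ and $1$. So $h_0\pi$ and
$(1+E)^{-1}\pi$ are tame. Over $\bar T$ the operator $d=d_0+d_1$ has square
zero, and $h=h_0(1+E)^{-1}$ contracts it in positive degrees. This proves i).

The element $v=(1-hd)(1)$ is a cocycle with values in $\pi V$. Every vector
of cohomological degree $1$ has positive height, and $h$ does not lower the
height. So $v_n(0)=1$ for all $n$, and $v\neq0$ in $V$. This proves ii).
\end{proof}

Since $R_{0,p}$ has finite global dimension, i) means that the complex which
computes $\Ext^\bullet_{R_0}(N,\bar T)$ is homotopy equivalent to a single
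projective module in degree $c$.

\section{Description of $\Irr^{r,s}(\cM)$ for $s<\infty$}\label{s5}

\begin{theorem}\label{A}
Let $\cM$ be a coherent $\cD_X$--module and $1\leq r<s<\infty$. The support
of $\Irr^{r,s}(\cM)$ is the analytic set
$$Z=\bigcup_{r<\sigma\leq s}\Sigma^\sigma .$$
For all $p$ in a dense open subset of $Z$, we have
$\cH^i(\Irr^{r,s}(\cM))_p\neq0$ if and only if $i$ is the codimension of $Z$
in $Y$ at $p$.
\end{theorem}

We first treat short intervals. We use the following remark. Let $d$ be a
differential, $h$ a map of degree $-1$, and $\phi=dh+hd$. If $\phi_i$ is
surjective and $\phi_{i+1}$ is injective, then $\phi$ is surjective on $H^i$.
If $\phi_i$ is injective and $\phi_{i-1}$ is surjective, then $\phi$ is
injective on $H^i$. In both cases $H^i=0$.

\begin{proposition}\label{local}
Let $p$ be a point of the submanifold $x''=0$, of codimension $c$ in $Y$.
\begin{enumerate}
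\item[i)] Let $\sigma\geq1$, and assume that $M_{\sigma+,p}$ is standard. For
$s\geq\sigma$ close to $\sigma$, the complex $\Irr^{\sigma,s}(\cM)_p$ is
concentrated in degree $c$.
\item[ii)] Let $\sigma>1$, and assume that the modules $N_0$, $N_1$,
$\operatorname{coker}\iota_0$, $\operatorname{coker}\iota_1$ attached to
$M_\sigma$ are standard at $p$. For $r\leq\sigma\leq s$ close to $\sigma$,
the complex $\Irr^{r,s}(\cM)_p$ is concentrated in degree $c$.
\item[iii)] If, in ii), $p\in\Sigma^\sigma$ and $r<\sigma$, then
$\cH^c(\Irr^{r,\sigma}(\cM))_p\neq0$.
\end{enumerate}
If $M_{\sigma+,p}=0$ in i), or $M_{\sigma,p}=0$ in ii), the corresponding
complex is acyclic.
\end{proposition}

\begin{proof}
Rescale $x'$ as in Proposition \ref{ck}. Compute the solution complex with
the resolution of Lemma \ref{res}. Replace an entry $P$ of its differential,
going from a basis vector of weight $w$ to one of weight $w'$, by
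$\theta^{-w'}P\theta^w$. This gives an isomorphic complex, whose differential
we call $d$.

A summand $f(x,t)t^j\theta^k\partial^\beta$ of $P$, of $\sigma$--order
$w'-w-e$ and with $f(x,0)\neq0$, becomes
$$(\theta^{-w'}f\theta^{w'})\,z^j\xi^\beta\,\theta^{-e}
\big(1+O(\theta^{-1})\big).$$
So $d$ is a matrix over $\cB$. Modulo $\cP+\cJ$ it is the transposed
differential of a free resolution of $M_{\sigma+,p}$. If $\sigma>1$, then
modulo $\cJ$ it is the transposed differential $\bar d$ of a free resolution
of $M_{\sigma,p}$.

i) Proposition \ref{ck} gives $h$ over $T$ such that $\phi_i-1$ has entries
in $\cP+\cJ$ for $i\neq c$. These $\phi_i$ are bijective on $\cQ_{\sigma,s}$
by Lemma \ref{inv}, and the remark above applies. When $M_{\sigma+,p}$ or
$M_{\sigma,p}$ is zero, its resolution is contractible and the same argument
applies in all degrees.

ii) By Lemma \ref{hnn} and Proposition \ref{ck}, the complex $\bar d$ over
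$\Lambda$ is homotopy equivalent to the complex of graded projective right
$\Lambda$--modules
$$\Ext^c_{R_0}(N_0,\Lambda)\xrightarrow{\ \iota_0^*-z\iota_1^*\ }
\Ext^c_{R_0}(N_1,\Lambda),$$
placed in degrees $c$ and $c+1$. Let $A$ be the equivalence from this complex
to $\bar d$, let $B$ be a homotopy inverse, and write
$1-AB=\bar dh+h\bar d$. Then $\bar dh+h\bar d=1$ outside degrees $c$ and
$c+1$.

The maps $\iota_0^*$ and $z\iota_1^*$ are surjective, because $\Ext^{c+1}$
vanishes for the two cokernels. They have degrees $0$ and $1$ in $z$. Choose
homogeneous right inverses $g_+$ of $\iota_0^*$ and $g_-$ of $-z\iota_1^*$.
Then $(\iota_0^*-z\iota_1^*)g_\pm=1-e_\pm$, where $e_\pm$ has degree $\pm1$.
In cohomological degree $c+1$ put
$$h_\pm=h+Ag_\pm(1+e_\pm+\dots+e_\pm^{k-1})B .$$
In that degree we obtain
\begin{equation}\label{pm}
\bar dh_\pm+h\bar d=1-Ae_\pm^kB,
\end{equation}
and $Ae_\pm^kB$ has entries in $\Lambda^\pm$ if $k$ is large.

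Lift $h$ and $h_+$ to $\cB$. By Lemma \ref{inv}, $\phi_i$ is bijective on
$\cQ_{r,s}$ for $i\neq c,c+1$, and $dh_++hd$ is surjective in degree $c+1$.
The remark gives $H^i=0$ for $i\neq c$.

iii) We first show that $\bar d$ has nonzero cohomology in degree $c$ with
values in $\mathbf V$. This concerns only $M_\sigma$, so for the next
argument we may assume $\sigma$ rational, by Lemma \ref{finite}. By the
involutivity theorem (\cite{L87}, or \cite{Ga} applied to the Rees ring), the
radical of the annihilator of $\gr^\sigma\cM_p$ is closed under the Poisson
bracket. After inverting $\theta$ it is a proper homogeneous ideal containing
$x''$. It is therefore stable under the derivations
$\partial/\partial\xi''_i$, so it is generated by elements which do not
involve $\xi''$. It follows that $M_{\sigma,p}\neq(x'',\xi'')M_{\sigma,p}$.
The same then holds for $N_0$, and $\Ext^c_{R_0}(N_0,V)\neq0$.

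The group $H^c(\bar d;\mathbf V)$ consists of the sequences
$(y_j)_{j\in\ZZ}$ in $\Ext^c_{R_0}(N_0,V)$ such that
$$\iota_0^*y_j=\iota_1^*y_{j-1}.$$
Both maps are surjective, so every $y_0$ extends to such a sequence. Thus
there is a cocycle $v$ with values in $\mathbf V$ which is not a coboundary.

For cochains $u,f,g$ of degrees $c$, $c+1$, $c-1$, define
$$\Delta(u,f,g)=(du+hdf,\ \phi_{c-1}g-hu),\qquad\Pi(u,f,g)=u-dg .$$
By (\ref{pm}), the matrices $\bar G_\pm(f,g)=(h_\pm f,\ f,\ g+hh_\pm f)$
satisfy the hypothesis of Lemma \ref{baire}. The element $(v,0,hv)$ is killed
by $\bar\Delta$ but not by $\bar\Pi$. Hence there is $(u,f,g)$ with values in
$\cQ_{r,\sigma}$ such that $\Delta(u,f,g)=0$ and $u\neq dg$.

The first equation gives $\phi_{c+2}\,df=dhdf=0$. So $df=0$, and then $du=0$.
Suppose that $u=dg_0$. The second equation gives
$$\phi_{c-1}(g_0-g)=dhg_0=\phi_{c-1}\,d\,\phi_{c-2}^{-1}hg_0 .$$
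So $g_0-g$ is a coboundary and $u=dg$, a contradiction. The class of $u$ is
therefore nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{finite}, locally only finitely many modules occur among the
$M_\sigma$ with $r<\sigma\leq s$ and $M_{r+}$. They are all supported in $Z$.
Near a smooth point of $Z$ write $Z=(x''=0)$. By Lemma \ref{generic}, there
is a dense open set of points $p$ at which Proposition \ref{local}\,i)
applies to $\sigma=r$ and Proposition \ref{local}\,ii) applies to every
$\sigma\in(r,s]$.

Fix such a point, and let $[r',s']\subset[r,s]$. By compactness we can divide
$[r',s']$ into finitely many closed intervals, each of which contains a value
of $\sigma$ and lies in the neighborhood of $\sigma$ given by the
proposition. By (\ref{tri}), $\Irr^{r',s'}(\cM)_p$ is concentrated in degree
$c$. The triangles (\ref{tri}) thus give short exact sequences in degree $c$.
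Since $p\in\Sigma^\sigma$ for some $\sigma\in(r,s]$, Proposition
\ref{local}\,iii) gives a nonzero subquotient of
$\cH^c(\Irr^{r,s}(\cM))_p$.

If $p\notin Z$, the same subdivision and the last assertion of the
proposition show that $\Irr^{r,s}(\cM)_p$ is acyclic.
\end{proof}

\section{Vanishing of $\Irr_Y(\cM)$}\label{s6}

Let $F_k\cA$ be the operators in $\cA$ of usual order at most $k$. Following
\cite{BG} and \cite{LMF}, we say that $\cM$ is \emph{Fuchsian along $Y$ at
$p$} if each element of $\cM_p$ is killed by an operator
$$\theta^k+f_1(x)\theta^{k-1}+\dots+f_k(x)+tQ,\qquad Q\in F_k\cA_p .$$

\begin{theorem}\label{B}
For a coherent $\cD_X$--module $\cM$ and $p\in Y$, the following are
equivalent:
\begin{enumerate}
\item[i)] $\Irr_Y(\cM)=0$ in a neighborhood of $p$;
\item[ii)] $p\notin\Sigma^\sigma$ for all $1<\sigma\leq\infty$;
\item[iii)] $\cM$ is Fuchsian along $Y$ at $p$.
\end{enumerate}
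\end{theorem}

The implication iii) $\Rightarrow$ i) is the theorem of \cite{LMF}.

\subsection{Series of infinite Gevrey order}

In this subsection $d$ is the transposed differential of a free resolution of
$\cU$ over $\cA$. It acts on each $t^n\cG_s$, and on $\cQ_{r,s}$ it computes
$\Irr^{r,s}(\cM)$. Its reduction $d^0(\theta)$ modulo $t$ comes from a
resolution of $\cN$.

\begin{proposition}\label{large}
If $p\notin\Sigma^\infty$, then $\Irr^{s,\infty}(\cM)=0$ near $p$ for all
large $s$.
\end{proposition}

\begin{proof}
Let $b\in\mathfrak a_p$ be monic. Then $\cN[b^{-1}]=0$, so $d^0$ has a
contraction $h$ over $\cD_Y[\theta][b^{-1}]$. Near $p$, the function $b(x,n)$
is invertible for $n\geq n_0$, and its inverse is tame. On
$t^{n_0}\cG_\infty$ we have $dh+hd=1+E$, where $E$ raises the order in $t$.
So $1+E$ is bijective there.

Each entry of $E$ is a sum of products of tame operators, functions and
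powers of $\theta$, with at least one factor $t$. As
$t\theta^k=z\theta^{k+1-\sigma}$, these entries belong to $\cP$ for large
$\sigma$, at all points near $p$. By (P), $1+E$ is bijective on
$t^{n_0}\cG_s$ for $s\geq\sigma$. Both complexes are thus acyclic, and so is
their quotient.
\end{proof}

\begin{proposition}\label{infty}
The set $\Sigma^\infty$ is contained in the support of $\Irr_Y(\cM)$.
\end{proposition}

\begin{proof}
We show that $\Irr_Y(\cM)_p\neq0$ for a dense set of points $p$ of
$\Sigma^\infty$. So we may move $p$ along $\Sigma^\infty$ finitely many
times, and we may assume $\Sigma^\infty=(x''=0)$, of codimension $c$.

\emph{Step 1: the module $\cN$ near $\theta=\infty$.} We apply Puiseux's
theorem with parameters at a generic point. Near $(p,\infty)$, the inverse
image of $W$ under a ramification $\theta=\hbar^{-k}$ is a finite union of
graphs $x''=g(x',\hbar)$ with $g(x',0)=0$. The difference of two of these
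functions has a component which is a unit times a power of $\hbar$.

The ring $\mathbb E=\CC\{x,\hbar\}[\hbar^{-1}]\langle\partial\rangle$ is flat
over $\cD_{Y,p}[\theta]$. The module $\cN^\sharp=\mathbb E\otimes\cN_p$ is
nonzero, since $\cO_Y[\theta]/\mathfrak a$ embeds in $\cN^a$ and
$p\in\Sigma^\infty$. It is a direct sum of modules supported on the graphs.
By Kashiwara's lemma in the coordinates $x'$ and $y=x''-g$, it is an iterated
extension of modules
\begin{equation}\label{piece}
\mathbb E/(\mathbb Ey+\mathbb EI),\qquad I\text{ a left ideal of }
\mathbb E'=\CC\{x',\hbar\}[\hbar^{-1}]\langle\partial'\rangle .
\end{equation}
Let $J=\gr I\cap\CC\{x',\hbar\}[\xi']$, where $\gr$ refers to the usual
order. Let $J_0\subset S$ be the reduction of $J$ modulo $\hbar$. After
moving $p$, the homogeneous ideal $J_0$ is either monic or the unit ideal. In
the second case the module (\ref{piece}) is zero and we discard it.

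\emph{Step 2: the equations for one coefficient.} Put
$$\Omega_\rho=\Big\{\sum|x_i'|<\rho,\ \max|x_i''|<\rho\Big\}.$$
We claim that, after rescaling $x'$, there are $\rho_0>0$ and integers
$n(\rho)$ with the following properties for $\rho\leq\rho_0$ and
$n\geq n(\rho)$.
\begin{enumerate}
\item[(a)] There are continuous operators $h_n$ on cochains over
$\cO(\Omega_\rho)$, compatible with restriction, such that
$d^0(n)h_n+h_nd^0(n)=1$ outside degree $c$.
\item[(b)] There is a cocycle $v_n$ of degree $c$ on $\Omega_{\rho_0}$ which
is not a coboundary on $\Omega_\rho$.
\end{enumerate}
We substitute $\hbar=n^{-1/k}$. Both properties are invariant under homotopy
equivalences over $\mathbb E$, so we can use any free resolution of
$\cN^\sharp$.

They are also stable under extensions. Indeed, for a triangular differential
the direct sum $h$ of the two homotopies gives an operator $\phi$ which is
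unipotent outside degree $c$. We replace $h$ by $\phi^{-1}h$ in degrees
$\leq c$ and by $h\phi^{-1}$ in degrees $>c$. Property (b) then follows from
the long exact sequence.

It remains to treat (\ref{piece}). When $|g_i|<\rho$, restriction to $y=0$
and division by the $y_i$ give a continuous homotopy equivalence with the
solution complex of $\mathbb E'/I$, shifted by $c$. Take the resolution of
$S/J_0$ used in Lemma \ref{delta}, with homogeneous entries. Since
$\CC\{x',\hbar\}[\xi']/J$ has no $\hbar$--torsion, it lifts to a graded
resolution of this module, and then to a filtered resolution of
$\mathbb E'/I$. The transposed differential has the form
$$d'=d_0+d_1+d_2+d_3 .$$
Here $d_2$ is divisible by $\hbar$ and does not lower the height, while $d_3$
raises the height and may have poles in $\hbar$.

Use the norm of Lemma \ref{delta} with parameter $1$, so that
$\mu_1(l)=1/(l+1)!$. We rescale so that all coefficients converge near the
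closed unit polydisc. Then $\|d_2\|=O(\hbar)$, and on vectors of height
$\geq l$ the norm of $d_3$ is at most $C(\hbar)/(l+1)$. So, in positive
degrees and for small $\hbar$,
$$d'h_0+h_0d'=1+E'+E'',\qquad\|E'\|\leq1/2,$$
where the $l$-th power of $(1+E')^{-1}E''$ has norm at most
$C'(\hbar)^l/l!$. This operator is therefore invertible.

All these operators preserve or raise the height. Hence they remain bounded
when the weights are multiplied by $\rho^{\rm height}$, $\rho\leq1$. The
space $\cO(\{\sum|x'_i|<\rho\})$ is the projective limit of the resulting
Banach spaces for radii smaller than $\rho$. This proves (a). As in
Proposition \ref{ck}, the cocycle $(1-hd')(1)$ takes the value $1$ at the
origin, which proves (b).

\emph{Step 3: a formal cocycle which is not equivalent to a convergent one.}
On the Fr\'echet space $t^{n(\rho)}\cO(\Omega_\rho)[[t]]$, put $h=(h_n)$ and
$\phi=dh+hd$. Outside degree $c$, the operator $\phi-1$ raises the order in
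$t$, so $\phi$ is invertible. Thus
$$u^{(n)}=(1-h\phi^{-1}d)(v_nt^n)$$
is a cocycle on $\Omega_{\rho_0}$ with first term $v_nt^n$. In degree $c$,
the continuous operator $\Pi_\rho=1-d\phi^{-1}h$ kills the coboundaries. For
$n\geq n(\rho)$, the coefficient of $t^n$ in $\Pi_\rho u^{(n)}$ is
$v_n-d^0(n)h_nv_n$, which is nonzero by (b).

Enumerate the pairs $(\rho_i,l_i)$, where $l_i$ and $1/\rho_i$ are positive
integers and $\rho_i\leq\rho_0$. Choose strictly increasing integers
$n_i\geq\max(n(\rho_i),n(\rho_0))$. Let $\tau_i$ delete the terms of degree
$<n(\rho_i)$ in $t$. Let $\ell_i(u)$ be the value of the coefficient of
$t^{n_i}$ in $\Pi_{\rho_i}u$ at a point of $\Omega_{\rho_i}$, chosen so that
$\ell_i(u^{(n_i)})\neq0$. By continuity, $|\ell_i|$ has a finite bound $C_i$
on the set of series $\sum_{n\geq n(\rho_i)}b_nt^n$ with
$\sup_{\Omega_{\rho_i}}|b_n|\leq l_i^n$. Choose constants $c_i$ successively
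so that the cocycle $u=\sum c_iu^{(n_i)}$ satisfies $|\ell_i(\tau_iu)|>C_i$
for all $i$. This is possible because later terms do not affect
$\ell_i(\tau_iu)$.

Suppose that $\Irr_Y(\cM)_p=0$. Then $u=b+dg$ near $p$, with $b$ convergent
and $g$ formal. For $\rho_i$ small,
$$\tau_iu=\tau_i\big(b+d(1-\tau_i)g\big)+d\tau_ig .$$
The first summand converges near $\overline\Omega_{\rho_i}\times\{0\}$, and
the second is killed by $\ell_i$. Keeping $\rho_i$ fixed and taking $l_i$
large, we get $|\ell_i(\tau_iu)|\leq C_i$, a contradiction.
\end{proof}

\subsection{Construction of a Fuchsian equation}

\begin{proposition}\label{fuchs}
If $p\notin\Sigma^\sigma$ for all $1<\sigma\leq\infty$, then $\cM$ is
Fuchsian along $Y$ at $p$.
\end{proposition}

\begin{proof}
Let $e\in\cM_p$. It suffices to find a Fuchsian operator $P$ which kills $e$
in $\cM[t^{-1}]$. Indeed, $\partial_t^lt^lP=(\theta+1)\cdots(\theta+l)P$ is
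then Fuchsian and kills $e$ in $\cM$ for large $l$. Write $F_k=F_k\cA_p$. We
call a finite set $\Phi\subset\ZZ^2$ \emph{sufficient} if, for some $k$,
$$\theta^ke\in\sum_{(i,j)\in\Phi}t^jF_{k-i}\,e .$$
The set $\{0\}$ is sufficient. If $\Phi$ and $\Phi'$ are sufficient and
$\gamma\in\Phi$, then so is
\begin{equation}\label{move}
(\Phi\setminus\{\gamma\})\cup(\gamma+\Phi')\cup\{\gamma+(1,0)\}.
\end{equation}
To see this, multiply the relation for $\Phi$ by the power of $\theta$ which
occurs in the relation for $\Phi'$. In the term indexed by $\gamma$, move this
power to the right; the commutator has lower order.

The hypothesis passes to the submodule generated by $e$. It gives a
sufficient set $\Phi_q$ for each $q\in[0,1]$, every element $(i,j)$ of which
either belongs to $\NN^2\setminus\{0\}$ or satisfies $(1-q)i+qj>0$. For
$0<q<1$, use an operator killing $e$ whose $\sigma$--symbol is $\theta^k$,
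where $\sigma=1/(1-q)$. For $q=1$, use (\ref{bf}). For $q=0$, the vanishing
of $M_{1+}$ and Lemma \ref{res} give an operator whose $1$--symbol has no
pole and is $\theta^k$ modulo $t$.

By compactness, $[0,1]$ is covered by finitely many closed intervals, on each
of which a single set $\Phi_q$ can be used. We add $(1,0)$ to these sets. For
small $\kappa>0$ we then have
$$(1-q)\exp(-\kappa i)+q\exp(-\kappa j)<1\qquad
\text{for }0<q<1,\ (i,j)\in\Phi_q .$$
Put $\psi(i,j)=\exp(-\kappa i)+\exp(-\kappa j)$. At a point $\gamma=(i,j)$,
apply (\ref{move}) with $\Phi'=\Phi_q$ and $q=\exp(-\kappa j)/\psi(\gamma)$.
This replaces $\gamma$ by points where $\psi$ is strictly smaller.

Start from $\{0\}$. All the points obtained satisfy $\psi\leq2$, and so
$i,j\geq-B$ for a fixed integer $B$. Given $B'$, only finitely many such
points have $i+j<B'$. We remove them in decreasing order of $\psi$. Thus for
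every $B'$ there is a sufficient set contained in
$\{i,j\geq-B,\ i+j\geq B'\}$.

Consider $\mathbf U=\bigoplus_{k,j}t^jF_ke$. It is finitely generated over
the Noetherian ring $\bigoplus_{k,j}t^jF_k$. Let $u$ and $v$ be the central
elements given by the inclusions $F_k\subset F_{k+1}$ and
$t^{j+1}F_k\subset t^jF_k$. They act injectively on $\mathbf U$. Placing
$\theta^ke$ in degree $(k,0)$, we have found $k$ such that
$$(uv)^B\theta^ke\in(u,v)^{B'}\mathbf U\cap(uv)^B\mathbf U .$$
For large $B'$ the right hand side is contained in $(u,v)(uv)^B\mathbf U$, by
the Artin--Rees lemma. Hence
\begin{equation}\label{ell}
\theta^ke\in F_{k-1}e+tF_ke .
\end{equation}

Finally, let $\mathbf R=\bigoplus_l(F_le/tF_le)u^l$. This is a cyclic module
over the Rees ring of $\cD_{Y,p}[\theta]$, in which $\Theta=u\theta$ is
central. By (\ref{ell}), $\Theta^k\mathbf R\subset u\mathbf R$. The
$u$--torsion submodule $\mathbf R'$ is finitely generated, so it is killed by
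some $u^l$. Moreover $\mathbf R'\cap u\mathbf R=u\mathbf R'$. It follows that
$\Theta^{kl}\mathbf R'=0$. With $b$ as in (\ref{bf}), the element
$u^{\deg b}\,b\,e$ lies in $\mathbf R'$. Therefore
$$\theta^{kl}\,b(x,\theta)\,e\in tF_{kl+\deg b}\,e ,$$
which is a Fuchsian equation for $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Assume i). By Proposition \ref{infty}, $p\notin\Sigma^\infty$. By Proposition
\ref{large} and (\ref{tri}), $\Irr^{1,s}(\cM)=0$ near $p$ for all large $s$.
Theorem \ref{A} now gives ii).

Assume ii). By Lemma \ref{finite}, a neighborhood of $p$ meets none of the
$\Sigma^\sigma$. Theorem \ref{A} and Proposition \ref{large} give i), and
Proposition \ref{fuchs} gives iii).

Finally, a Fuchsian operator has the form (\ref{bf}), and its
$\sigma$--symbol is $\theta^k$ for every $\sigma>1$. So iii) implies ii).
\end{proof}

\section*{Conclusions}

1) Take $Y$ connected and small, and let
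$\mathcal S=\{\sigma\in(1,\infty):\Sigma^\sigma=Y\}$. By Section \ref{s2},
$\mathcal S$ is closed in $(1,\infty)$, and it is a finite union of rational
points and of intervals with rational or infinite endpoints. The proof of
Theorem \ref{A} involves only finitely many modules as $r$ and $s$ vary. So
there is a dense open subset of $Y$ on which all the $\Irr^{r,s}(\cM)$ with
$s<\infty$ are concentrated in degree $0$. On this subset the
$\Irr_Y^{(s)}(\cM)$ form a filtration by subsheaves, which grows between $r$
and $s$ if and only if $\mathcal S$ meets $(r,s]$. Thus, at a generic point,
\emph{$\mathcal S$ is the closure in $(1,\infty)$ of the set of Gevrey
indices of the solutions of $\cM$ modulo convergent series.}

2) The sets $\Sigma^\sigma$ of an extension are the unions of those of the
submodule and of the quotient. By Theorem \ref{A}, the same holds for the
supports of the $\Irr_Y^{(s)}$ with $s<\infty$. By Theorem \ref{B}, the
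vanishing of $\Irr_Y$ passes to all coherent subquotients. For holonomic
modules these are consequences of Mebkhout's perversity theorem \cite{Me}.

3) Let $P=\partial_t-A(x,t,\partial_x)$, where $A$ is a square matrix of any
order. The formal Cauchy problem for $Pu=f$ has a unique solution. So the
Cauchy--Kovalevskaya theorem holds at all points of $Y$ near $p$ if and only
if $P$ is bijective on $\cQ_{1,\infty}$ near $p$. By Theorem \ref{B}, this
happens if and only if the module defined by $P$ is Fuchsian along $Y$ at
$p$.

4) For the single equation $\partial_x^b-\partial_t^a$ with $0<a<b$, we have
$\mathcal S=(1,b/a]$. Adding the Euler equation $ax\partial_x+b\theta-\beta$
gives the hypergeometric system of \cite{FC}, and reduces $\mathcal S$ to
$\{b/a\}$. Its irregularity has support $Y$, but its stalk at $x=0$ is zero
\cite{FC}. So the dense open subset in Theorem \ref{A} cannot be replaced by
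all of $Z$, and the neighborhood in Theorem \ref{B} cannot be replaced by the
point $p$. The set $\Sigma^\infty$ is also needed. For $\theta^2+\partial_x$
all the $\Sigma^\sigma$ with $\sigma<\infty$ are empty, while
$\sum c_ne^{-n^2x}t^n$ is a formal solution for every sequence $(c_n)$.

\end{document}
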